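# D'Angelo's degree conjecture for degenerate geometric rank and up to exponential codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Angelo conjectured that a rational proper map $\mathbb B^n\to\mathbb B^N$, $n\ge3$, has degree at most $(N-1)/(n-1)$. We prove this sharp bound for all maps of non-maximal geometric rank, in every codimension. We also prove it for all maps when $N\le n(n-1)+\binom{n-1}{3}$ or $N\le 2^{n-2}$. The previously known range was $N\le 4n-6$. Without any restriction, we show that the degree is at most $\big(\frac{N-1}{n-1}\big)^{n/(n-1)}$. The previous general bounds were quadratic in $N$.

## 1. Introduction

Let $f:\mathbb B^n\to\mathbb B^N$, $n\ge2$, be a proper holomorphic map between unit balls. If $f$ is $C^{N-n+1}$ up to the boundary, then it is rational [Fo]. Write $f=(P_1,\dots,P_N)/P_0$ in lowest terms and set $\deg f=\max_j\deg P_j$.

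**Conjecture (D'Angelo; see [DKR, DL]).** Every rational proper map satisfies $\deg f\le 2N-3$ if $n=2$, and
$$\deg f\le \frac{N-1}{n-1}\qquad\text{if } n\ge3. \tag{1}$$

Equality in (1) holds for the generalized Whitney maps $(z',z_nz',\dots,z_n^{d-1}z',z_n^d)$, where $z'=(z_1,\dots,z_{n-1})$.

### Previous results

Huang [H2] attached to $f$ its *geometric rank*, an integer between $0$ and $n-1$. We recall the definition in §5. The rank is called *degenerate* if it is at most $n-2$. To my knowledge, the best results on the conjecture are the following.

* It holds for monomial maps, by D'Angelo–Kos–Riehl [DKR] for $n=2$ and Lebl–Peters [LP] for $n\ge3$.
* It holds for maps of geometric rank one when $n\ge3$, by Huang–Ji–Xu [HJX].
* It holds for $N\le 4n-6$, $n\ge7$, by Ji–Yin [JY].
* It holds for $(n,N)=(2,4)$, by Hu–Shi–Yuan [HSY].
* For $N=n(n+1)/2$ and geometric rank $n-1$, Al Helal [A] proved $\deg f\le n+1$.
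* In general $\deg f\le \frac{N(N-1)}{2(2n-3)}$, by Meylan [Me] for $n=2$ and D'Angelo–Lebl [DL] for all $n$.

The related Huang–Ji–Yin gap conjecture, which concerns the dimension of the span of the image, was recently proved by Wang–Yue–Zhou [WYZ].

### New results

Throughout, $f:\mathbb B^n\to\mathbb B^N$ is a rational proper map of degree $d$.

**Theorem A.** *For all $N\ge n\ge2$,*
$$d\le\left\lfloor\frac{N-1}{n-1}\right\rfloor^{\frac n{n-1}}.$$

**Theorem B.** *If $n\ge3$ and $f$ has geometric rank at most $n-2$, then (1) holds. There is no restriction on $N$.*

**Theorem C.** *If $n\ge3$ and*
$$N\le\max\left\{n(n-1)+\binom{n-1}{3},\ 2^{n-2}\right\},$$
*then (1) holds. There is no restriction on the geometric rank.*

By Theorem C, whenever $n\ge3$ and $d(n-1)\le 2^{n-2}$, the least target dimension of a proper map of degree $d$ on $\mathbb B^n$ is exactly $d(n-1)+1$. For $N=n(n+1)/2$ and $n\ge3$, it improves the bound $n+1$ to $(n+2)/2$.

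The full conjecture is not proved here. We make no progress for $n=2$. For $n\ge3$, the remaining case is that of maximal geometric rank with $N$ beyond the range of Theorem C. In that case Theorem A gives (1) up to a factor $N^{1/(n-1)}$.

### Method

The strategy resembles that of Kim and Zaitsev [KZ]. They study CR maps between Levi-degenerate orbits in Grassmannians, which consist of subspaces on which a Hermitian form has a kernel. They count the mutually orthogonal vectors supplied by the Levi form, and they recover what the Levi form misses from higher-order tensors involving its null directions.

The sphere is Levi-nondegenerate, but the set of complex lines tangent to it is an orbit of this kind. It is a real hypersurface in $Gr(2,n+1)$, foliated by the spaces $\mathbb P^{n-2}$ of tangent lines through a fixed boundary point. We study the map that sends a line to the span of its image.

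Orthogonality shows that these spans have projective dimension at most $(N-1)/(n-1)$. The difference between $d$ and this dimension is measured by a filtration of the span. We control the filtration by differentiating as the line turns about the boundary point. Theorem C uses higher derivatives along the leaves $\mathbb P^{n-2}$.

No theorem of [KZ] is needed. Orthogonality of spans was used systematically by Gao and Ng [GN]. Lemma 2 is an explicit form of the argument behind the Grauert–Mülich theorem [OSS]. Differentiating polynomials divisible by a moving linear form is a standard device in hyperplane restriction problems; see for instance [HSY, §2].

## 2. A filtration that computes the degree

Give $U=\mathbb C^{n+1}$ and $E=\mathbb C^{N+1}$ the Hermitian forms
$$\langle Z,W\rangle=-Z_0\overline W_0+\sum_{j\ge1}Z_j\overline W_j.$$
Let $F:U\to E$ be the homogenization of $(P_0,\dots,P_N)$ to degree $d$. Its components have no common factor, so their common zero set has codimension at least two.

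By properness, $\langle F(Z),F(Z)\rangle=0$ whenever $\langle Z,Z\rangle=0$. Consider the irreducible variety of flags (point, hyperplane through the point) in $\mathbb P(U)$. The flags $([x],\mathbb P(x^\perp))$ with $x$ null form a totally real submanifold of maximal dimension. Therefore
$$\text{the flags }([x],\mathbb P(x^\perp))\text{ with }x\text{ null are Zariski dense.}\tag{2}$$
This gives the usual polarized identity:
$$\langle Z,W\rangle=0\ \Longrightarrow\ \langle F(Z),F(W)\rangle=0.\tag{3}$$

For linearly independent $x,e\in U$ and $j\ge0$, put
$$\operatorname{Syz}_j(x,e)=\{\sigma\in E^*[s]:\ \deg\sigma\le j,\quad \sigma(s)\cdot F(x+se)\equiv0\},$$
and set $\operatorname{Syz}_{-1}=0$. Let $L=\operatorname{span}(x,e)$. After homogenization, $\operatorname{Syz}_j(x,e)$ is the kernel of the map
$$E^*\otimes\operatorname{Sym}^jL^*\longrightarrow\operatorname{Sym}^{j+d}L^*$$
given by $F|_L$. Hence its dimension depends only on $L$.

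Suppose $F$ has no zero on $L\setminus\{0\}$. Then two general linear combinations of its components are coprime binary forms of degree $d$. They generate all forms of degree at least $2d-1$. So the map above is onto for $j\ge d-1$, and
$$\dim\operatorname{Syz}_j=(j+1)(N+1)-(j+d+1)=(j+1)N-d\qquad(j\ge d-1).\tag{4}$$

Call $L$ *general* if $F$ has no zero on $L\setminus\{0\}$ and $\dim\operatorname{Syz}_j$ takes its minimal value for each $j\le d$. The general planes form a nonempty Zariski open subset of $Gr(2,U)$. Over the set of pairs $(x,e)$ that span a general plane, every $\operatorname{Syz}_j$ is an algebraic vector bundle.

For such a pair, let
$$K_j=\{\sigma(0):\sigma\in\operatorname{Syz}_j\}\subset E^*.$$
These spaces increase with $j$ and annihilate $F(x)$. Evaluation at $0$ has kernel $s\operatorname{Syz}_{j-1}$, so
$$\dim K_j=\dim\operatorname{Syz}_j-\dim\operatorname{Syz}_{j-1}.$$
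For $a\ge1$ define
$$Y^a(x,e)=\operatorname{Ann}(K_{a-1})/\mathbb CF(x),\qquad y_a=\dim Y^a=N-\dim K_{a-1}.$$
Thus $Y^1\supset Y^2\supset\cdots$ are vector bundles.

**Lemma 1.** *We have $Y^1(x,e)=\operatorname{span}\{F(x+se):s\in\mathbb C\}/\mathbb CF(x)$, and*
$$d=y_1+y_2+y_3+\cdots.$$

*Proof.* The first statement follows from the definition of $K_0$. For $j\ge d-1$, (4) gives $\sum_{a=1}^{j+1}y_a=(j+1)N-\dim\operatorname{Syz}_j=d$. ∎

We write $\partial_u$ for the holomorphic derivative with respect to $e$ in the direction $u\in U$.

**Lemma 2.** *Fix $x$ and let $a\ge1$. If $v(e)\in E/\mathbb CF(x)$ is a local holomorphic section of $Y^{a+1}$, then $\partial_uv$ is a section of $Y^a$.*

*Proof.* Let $\sigma(x,e;s)$ be a local holomorphic section of $\operatorname{Syz}_{a-1}$, with both $x$ and $e$ varying. Differentiate $\sigma\cdot F(x+se)=0$ in the direction $u$, first in $e$ and then in $x$:
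$$\partial_u\sigma\cdot F+s\,\sigma\cdot dF(u)=0,\qquad \partial^x_u\sigma\cdot F+\sigma\cdot dF(u)=0.$$
Here $F$ and $dF$ are evaluated at $x+se$. It follows that $\partial_u\sigma-s\,\partial_u^x\sigma\in\operatorname{Syz}_a$. Setting $s=0$ gives $\partial_u\sigma(0)\in K_a$.

Now $v$ is annihilated by $K_a\supset K_{a-1}$. Differentiating $\sigma(0)\cdot v=0$ gives
$$\sigma(0)\cdot\partial_uv=-\partial_u\sigma(0)\cdot v=0.$$
Since $\sigma$ was arbitrary, $K_{a-1}$ annihilates $\partial_uv$. ∎

## 3. Lines through a boundary point

The set of general planes is connected and dense. It contains positive definite planes and indefinite planes, so it contains a plane on which the Hermitian form is degenerate. **From now on, fix a vector $x$ spanning the kernel of the form on one such plane.** Then $x$ is null, and $F(x)$ is nonzero and null.

Put $m=n-1$. Write
$$X=x^\perp=\mathbb Cx\oplus T,$$
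where $T$ is positive definite of dimension $m$. Let $\Omega$ be the Zariski open set of $e\in U$ for which $L_e=\operatorname{span}(x,e)$ is a general plane. By the choice of $x$, $\Omega\cap T\neq\emptyset$. We abbreviate $Y^a(x,e)$ to $Y^a(e)$ and set
$$H=F(x)^\perp/\mathbb CF(x)\ \subset\ E_x=E/\mathbb CF(x).$$
The space $H$ is **positive definite of dimension $N-1$**.

Let $R$ be the ring of polynomials in $\overline W$, for $W\in X$. It is a polynomial ring in $n$ variables. Its linear forms are the functions $\ell_u(W)=\langle u,W\rangle$, with $u\in U/\mathbb Cx$. By (3), there is a well-defined linear map
$$E_x\to R_d,\qquad v\mapsto\widehat v,\qquad \widehat v(W)=\langle v,F(W)\rangle .$$

If $e\in\Omega\cap T$, then $Y^1(e)\subset H$ by (3). By Lemma 1, for $v\in H$ we have
$$v\perp Y^1(e)\iff \widehat v|_{L_e}=0.\tag{5}$$
Since $H$ is positive definite, $v\mapsto\widehat v$ is injective on $Y^1(e)$ for these $e$.

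**Lemma 3.** $m\,y_1\le N-1$.

*Proof.* Almost every orthonormal basis $e_1,\dots,e_m$ of $T$ lies in $\Omega$. The planes $L_{e_i}$ are pairwise orthogonal. By (3), so are the subspaces $Y^1(e_i)\subset H$. ∎

Lemmas 1 and 3 give
$$y_2=0\ \Longrightarrow\ d=y_1\le\frac{N-1}{n-1}.\tag{6}$$

**Lemma 4.** *If $e\in\Omega$ and $v\in Y^a(e)$, then $\ell_e^a$ divides $\widehat v$.*

*Proof.* If $W\in X$ and $\ell_e(W)=0$, then $W\perp L_e$. So the case $a=1$ follows from (3).

Assume the statement for $a$, and extend $v\in Y^{a+1}(e)$ to a local holomorphic section. Since $Y^{a+1}\subset Y^a$, we can write $\widehat{v(e)}=\ell_e^a\,c(e)$, where the polynomial $c(e)$ depends holomorphically on $e$. Choose $u\notin L_e$. By Lemma 2 and the inductive hypothesis,
$$\widehat{\partial_uv}=a\,\ell_e^{a-1}\ell_u\,c+\ell_e^a\,\partial_uc$$
is divisible by $\ell_e^a$. Hence $\ell_e$ divides $c$. ∎

We also need the spaces
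$$Y^{a,b}(e)=\{v\in Y^a(e):\ \ell_e^b\text{ divides }\widehat v\}.$$
They are kernels of algebraic bundle maps, and they do not depend on $b$ once $b>d$. We can therefore choose two nonempty Zariski open sets:

* $\Omega'\subset\Omega$, on which all $Y^{a,b}$ are vector bundles and $v\mapsto\widehat v$ is injective on $Y^1(e)$;
* $T'\subset\Omega\cap T$, on which all $Y^{a,b}$, restricted to $T$, are vector bundles.

We do not claim that $T'\subset\Omega'$. Sections 4 and 5 use $\Omega'$, and §6 uses $T'$.

## 4. Proof of Theorem A

### Two counting results

Let $\varepsilon_1,\varepsilon_2,\dots$ be the standard basis vectors of $\mathbb Z^n$. The Loomis–Whitney inequality [LW] states that a finite set $\mathcal A\subset\mathbb Z^n$ satisfies
$$|\mathcal A|^{n-1}\le\prod_{i=1}^n|\pi_i(\mathcal A)|,$$
where $\pi_i$ forgets the $i$-th coordinate.

Macaulay's theorem [Ma] states that, among sets of a given number of monomials of degree $\delta$ in $p$ variables, the lexicographic initial segment has the fewest monomial multiples of degree $\delta+1$. We use it in the following form.

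**Lemma 5.** *Select $p\ge2$ of the coordinates. Let $S_b$ be the set of exponent vectors of degree $b$ supported in these coordinates. Put $s_b=|S_b|=\binom{p-1+b}{b}$, and $s_b=0$ for $b<0$. Let $b,k\ge0$, and let $\mathcal C$ be a finite set of exponent vectors with $|\mathcal C+S_b|\le w\le s_k$. Then*
$$|\mathcal C|\le w\,s_{k-b}/s_k .$$

*Proof.* Since $S_b=S_{b-1}+S_1$, it suffices to treat $b=1$ and iterate. If $k=0$, then $\mathcal C$ is empty because $p\ge2$. Let $k\ge1$. We first show that
$$|\mathcal C|\le s_{k-1}\ \Longrightarrow\ |\mathcal C+S_1|\ge|\mathcal C|\,s_k/s_{k-1}.\tag{7}$$

Partition $\mathcal C$ according to the unselected coordinates and the sum of the selected ones. The parts remain disjoint after adding $S_1$. So we may assume that $\mathcal C$ is a set of monomials of one degree $\delta$ in $p$ variables. After a translation, $\delta\ge k-1$.

By Macaulay's theorem we may replace $\mathcal C$ by the initial segment of the same size. All its members are divisible by the $(\delta-k+1)$-th power of the first variable. Thus we may assume $\mathcal C\subset S_{k-1}$.

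Give the pair $(\alpha,\alpha+\varepsilon_i)$, $\alpha\in\mathcal C$, the weight $\alpha_i+1$. Each $\alpha$ carries total weight $k-1+p$, and each element of $\mathcal C+S_1$ receives weight at most $k$. Since $s_k/s_{k-1}=(k-1+p)/k$, this proves (7).

It remains to exclude $|\mathcal C|>s_{k-1}$. In that case let $\mathcal C'$ consist of the $s_{k-1}$ lexicographically smallest elements of $\mathcal C$. By (7), $|\mathcal C'+S_1|\ge s_k$. The largest element of $\mathcal C+S_1$ is not in $\mathcal C'+S_1$. So $|\mathcal C+S_1|>s_k$, a contradiction. ∎

For a nonzero polynomial $g$ in ordered variables, let $\nu(g)$ be the lexicographically smallest exponent occurring in $g$. Then $\nu(gh)=\nu(g)+\nu(h)$. The first coordinate of $\nu(g)$ is the multiplicity of the first variable as a factor of $g$. For a finite-dimensional space $V$ of polynomials, the set $\nu(V):=\nu(V\setminus\{0\})$ has exactly $\dim V$ elements.

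### Growth of the filtration

**Proposition 6.**

1. $d^{\,n-1}\le y_1^{\,n}$.
2. *If $y_2>0$, then $y_1\ge n$.*
3. *If $y_1\le\binom{n-1+k}{k}$, then $d\le(1+k/n)\,y_1$.*

*Proof.* Fix $e\in\Omega'$. Choose variables $\xi_1,\dots,\xi_n$ of $R$ with $\xi_1=\ell_e$. Put
$$\mathcal A_a=\nu\big(\widehat{Y^a(e)}\big)-a\varepsilon_1 .$$
By Lemma 4, $\mathcal A_a$ consists of exponent vectors of degree $d-a$. By injectivity, $|\mathcal A_a|=y_a$. We claim that
$$\mathcal A_{a+1}+\varepsilon_i\subset\mathcal A_a\qquad(a\ge1,\ 1\le i\le n).\tag{8}$$

For $i=1$ this follows from $Y^{a+1}\subset Y^a$. Let $i\ge2$, and choose $u$ with $\ell_u=\xi_i$. Take $0\ne v\in Y^{a+1}(e)$, and set $\alpha=\nu(\widehat v)$ and $b=\alpha_1$. Extend $v$ to a local section of $Y^{a+1,b}$, so that $\widehat{v(e')}=\ell_{e'}^b\,c(e')$ with $\xi_1\nmid c(e)$. At $e$ we have
$$\widehat{\partial_uv}=b\,\xi_1^{b-1}\xi_i\,c+\xi_1^b\,\partial_uc.$$
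Hence $\nu(\widehat{\partial_uv})=\alpha-\varepsilon_1+\varepsilon_i$. By Lemma 2, $\partial_uv\in Y^a(e)$. This proves (8).

The sets $\mathcal A_a$ are disjoint, so their union $\mathcal A$ has $d$ elements by Lemma 1. By (8), $\pi_i(\mathcal A)=\pi_i(\mathcal A_1)$ for every $i$, and this set has at most $y_1$ elements. The Loomis–Whitney inequality gives part 1. Part 2 is immediate from (8).

For part 3, use Lemma 5 with $p=n$. By (8), $\mathcal A_a+S_{a-1}\subset\mathcal A_1$, so $y_a\le y_1s_{k-a+1}/s_k$. Now sum over $a$ and use $s_0+\dots+s_k=\frac{n+k}{n}s_k$. ∎

Part 1 and Lemma 3 prove **Theorem A**. ∎

For $n=2$, part 3 with $k=y_1-1$ gives $d\le y_1(y_1+1)/2\le N(N-1)/2$, which recovers Meylan's bound.

## 5. Proof of Theorem B

We recall Huang's normalization ([H1, Lemma 5.3]; see also [HJY, Lemma 2.1 and Definition 2.2]). Let $\zeta\in\partial\mathbb B^n$. Projective transformations carry the two balls to Siegel domains $\{\operatorname{Im}w>|z|^2\}$, and carry $\zeta$ and $f(\zeta)$ to $0$. They can be chosen so that the map becomes $(\tilde f,\phi,g)$, with values in $\mathbb C^{n-1}\times\mathbb C^{N-n}\times\mathbb C$, where
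$$\tilde f=z+\tfrac i2A_\zeta(z)w+o_{wt}(3),\qquad\phi=\phi^{(2)}(z)+o_{wt}(2),\qquad g=w+o_{wt}(4).$$
Here $z$ has weight $1$ and $w$ has weight $2$. The map $A_\zeta$ is linear, $\phi^{(2)}$ is homogeneous quadratic, and
$$\big(A_\zeta(z)\cdot\bar z\big)\,|z|^2=|\phi^{(2)}(z)|^2.\tag{9}$$
The *geometric rank* of $f$ is $\max_\zeta\operatorname{rank}A_\zeta$.

By (6), Theorem B follows from the next statement.

**Proposition 7.** *If $y_2>0$, then $f$ has geometric rank $n-1$.*

*Proof.* Call a flag (point, hyperplane) *free* if the derivatives of orders $0,1,2$ of the restriction of $F$ to the hyperplane, in an affine chart, are linearly independent at the point. Equivalently, linear combinations of the restricted components realize every $2$-jet there. Freeness is Zariski open. It is invariant under projective transformations and under multiplication of $F$ by a local nonvanishing holomorphic function.

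We first find one free flag. Take $e_0\in\Omega'$ and $0\neq v\in Y^2(e_0)$. Let $b\ge2$ be the multiplicity of $\ell_{e_0}$ in $\widehat v$. Extending $v$ to a section of $Y^{2,b}$ gives a holomorphic family
$$\ell_e^b\,c(e)\in\widehat{E_x},\qquad \ell_{e_0}\nmid c(e_0).$$
Choose $0\ne W\in X$ with $\ell_{e_0}(W)=0$ and $c(e_0)(W)\ne0$. Choose $u$ with $\ell_u(W)=1$. For $j=0,1,2$ we have
$$\partial_u^{\,b-j}\big(\ell_e^b\,c(e)\big)=\ell_e^j\,c_j(e)\in\widehat{E_x},\qquad c_j(e_0)(W)=\frac{b!}{j!}\,c(e_0)(W)\ne0 .$$

Let $e$ vary near $e_0$ subject to $\ell_e(W)=0$. In the chart $\ell_u=1$ of $\mathbb P(X)$, the lowest Taylor term of $\ell_e^jc_j(e)$ at $W$ is a nonzero multiple of $\ell_e^j$. These $\ell_e$ fill an open subset of the linear forms vanishing at $W$, so their $j$-th powers span all forms of degree $j$ in the chart. Hence $\widehat{E_x}$ realizes every antiholomorphic $2$-jet at $W$. Its members are conjugates of linear combinations of the components of $F|_X$. So the flag $([W],\mathbb P(X))$ is free.

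By (2), some boundary point $\zeta$ forms a free flag with its complex tangent hyperplane. In the normalization at $\zeta$ this hyperplane is $\{w=0\}$, and the $2$-jet of $(1,\tilde f,\phi,g)$ on it is $(1,z,\phi^{(2)}(z),0)$. Freeness therefore says that the coefficient vectors of the monomials $z_iz_j$, $i\le j$, in $\phi^{(2)}$ are linearly independent. In particular $\phi^{(2)}(z)\ne0$ for $z\ne0$. By (9), $A_\zeta$ is injective. ∎

## 6. Proof of Theorem C

Put $\Delta=d-y_1=\sum_{a\ge2}y_a$. We will enlarge the $m$ orthogonal subspaces of Lemma 3, keeping them orthogonal, to account for $\Delta$. In this section $e$ varies only in $T$, so all sections and their derivatives take values in $H$.

For $b\ge2$ let $G^b$ be the bundle $Y^{2,b}$ over $T'$, and put
$$\gamma_b=\operatorname{rank}G^b-\operatorname{rank}G^{b+1}.$$
We have $Y^b\subset G^b$ by Lemma 4, and $G^b=0$ for $b>d$ by injectivity. Therefore
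$$\Delta\le\sum_{b\ge2}\operatorname{rank}G^b=\sum_{b\ge2}(b-1)\gamma_b.\tag{10}$$

### One extra order of vanishing

**Lemma 8.** *Let $e_0\in T'$ and $e_0'\in\Omega\cap T$ be orthogonal, and let $v$ be a holomorphic section of $G^b$ near $e_0$. Then all derivatives of $v$ of order at most $b$ at $e_0$ are orthogonal to $Y^2(e_0')$.*

*Proof.* We work with germs at $(e_0,e_0')$ of functions holomorphic in $(e,\overline{e'})$. The function $\rho=\langle e,e'\rangle$ vanishes at this point and has nonzero differential.

Write $\widehat{v(e)}=\ell_e^b\,c(e)$. Then
$$\langle v(e),F(x+se')\rangle=\bar s^{\,b}\rho^b\,c(e)(x+se').$$
Every local section of $Y^1$ near $e_0'$ is a combination, with holomorphic coefficients, of finitely many sections $F(x+s_je')$. So its pairing with $v(e)$ is divisible by $\rho^b$.

Let $v'$ be a section of $Y^2$ near $e_0'$, and write $\langle v(e),v'(e')\rangle=\rho^b\Psi$. Differentiate with respect to $\overline{e'}$ in the direction $\overline{e_0}$:
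$$\langle v(e),\partial_{e_0}v'(e')\rangle\equiv b\,\rho^{b-1}\langle e,e_0\rangle\,\Psi\pmod{\rho^b}.$$
By Lemma 2, $\partial_{e_0}v'$ is a section of $Y^1$, so the left side is divisible by $\rho^b$. The germ $\langle e,e_0\rangle$ is a unit. Hence $\rho$ divides $\Psi$, and $e\mapsto\langle v(e),v'(e_0')\rangle$ vanishes to order at least $b+1$ at $e_0$. ∎

### Enlarging the orthogonal subspaces

Choose an orthonormal basis $e_1,\dots,e_m$ of $T$ contained in $T'$, and write $\ell_i=\ell_{e_i}$. Choose sets $D_i\subset\{1,\dots,m\}\setminus\{i\}$ such that
$$j\in D_i\ \Longrightarrow\ i\notin D_j.\tag{11}$$

For $b\ge2$, let $J_{i,b}$ be the span of the monomials of degree $b$ in the variables $\ell_j$, $j\in D_i$, other than the pure powers $\ell_j^b$. For $h\in J_{i,b}$, let $h(\partial)$ be the operator obtained by replacing each $\ell_j$ with $\partial_{e_j}$.

Define $H_i\subset H$ to be the span of $Y^1(e_i)$ and of all vectors
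$$\eta=\big(h(\partial)v\big)(e_i),\tag{12}$$
where $b\ge2$, $h\in J_{i,b}$, and $v$ is a holomorphic section of $G^b$ near $e_i$. If $\widehat{v(e)}=\ell_e^b\,c(e)$, the Leibniz rule gives
$$\widehat\eta\equiv b!\,h\,c(e_i)\pmod{\ell_i}.\tag{13}$$

**Lemma 9.** *The spaces $H_1,\dots,H_m$ are pairwise orthogonal.*

*Proof.* Let $i\neq j$. We already know that $Y^1(e_i)\perp Y^1(e_j)$.

Let $\eta$ be a vector (12) formed at $e_i$. On $L_{e_j}$, every $\ell_k$ with $k\ne j$ vanishes. So $\ell_i$ vanishes there, and so does $h$, since it contains no pure power. By (13) and (5), $\eta\perp Y^1(e_j)$. The same holds with $i$ and $j$ exchanged.

Finally, let $\eta$ and $\eta'$ be vectors (12) formed at $e_i$ and $e_j$. By (11) and symmetry, we may assume $i\notin D_j$. Then $\eta'$ is a derivative at $e_j$ of a section of $Y^2$ along the affine space
$$e_j+\operatorname{span}\{e_k:k\in D_j\}\subset e_i^\perp .$$
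By Lemma 8, $\eta$ is orthogonal to all values of that section on this affine space near $e_j$. Hence $\eta\perp\eta'$. ∎

Put $w_i=\dim H_i-y_1$. Lemma 9 gives
$$N-1\ge m\,y_1+\sum_{i=1}^mw_i.\tag{14}$$

Let $C_{i,b}\subset R/(\ell_i)$ be the image of $G^b(e_i)$ under the map $v\mapsto\widehat v/\ell_i^b \bmod \ell_i$. The kernel is $G^{b+1}(e_i)$, so $\dim C_{i,b}=\gamma_b$.

The map $H_i\to R/(\ell_i)$, $v\mapsto\widehat v\bmod\ell_i$, kills $Y^1(e_i)$. By (13), its image contains the span $J_{i,b}\,C_{i,b}$ of all products. Thus
$$w_i\ge\dim\big(J_{i,b}\,C_{i,b}\big)\qquad\text{for every }b\ge2.\tag{15}$$

### The cubic range

Suppose that (1) fails. By (6), $y_2>0$. So $y_1\ge n$ by Proposition 6, and some $\gamma_b$ is positive by (10).

Take $D_i=\{1,\dots,i-1\}$. The space $J_{i,b}$ contains the monomials $\ell_j^{b-1}\ell_k$ with $j<k<i$. Since $R/(\ell_i)$ is a domain, (15) gives $w_i\ge\binom{i-1}2$. By (14),
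$$N-1\ge n(n-1)+\binom{n-1}{3}.$$
So (1) holds whenever $N\le n(n-1)+\binom{n-1}3$.

For $n=3,\dots,9$ this threshold equals $6,13,24,40,62,91,128$, and in each case it is at least $2^{n-2}$. It remains to treat $N\le2^{n-2}$ for $n\ge10$.

### The exponential range

Let $n\ge10$, and put
$$p=\lfloor n/2\rfloor-2\ge3,\qquad\tau=\binom{2p}{p-1}.$$
Take $D_i=\{i+1,\dots,i+p+1\}$, with indices modulo $m$. Since $2(p+1)<m$, condition (11) holds.

**Lemma 10.** *For every $i$, we have $w_i\ge\min(\Delta,\tau)$.*

*Proof.* Choose variables for $R/(\ell_i)$ as follows. The first is $\lambda=\sum_{j\in D_i}\ell_j$. The next $p$ are all but one of the $\ell_j$, $j\in D_i$. Complete these to a basis of the linear forms. We use the notation of Lemma 5 for the $p$ variables just selected.

For $j\in D_i$ and $b\ge2$ we have
$$\ell_j^b\equiv\ell_j^{b-1}(\ell_j-\lambda)\pmod\lambda,$$
and the right side belongs to $J_{i,b}$. So every monomial of degree $b$ in the selected variables is congruent modulo $\lambda$ to an element of $J_{i,b}$. Since $\lambda$ is the first variable, this gives $S_b\subset\nu(J_{i,b})$. By (15),
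$$|\nu(C_{i,b})+S_b|\le w_i .$$

Note that $s_{p+1}=\tau$. If $w_i>\tau$, there is nothing to prove. Otherwise Lemma 5 gives $\gamma_b\le w_i\,s_{p+1-b}/\tau$ for all $b\ge2$. The sum $\sum_{b\ge2}(b-1)s_{p+1-b}$ is the coefficient of $t^{p-1}$ in $(1-t)^{-2}(1-t)^{-p}$, which is $\binom{2p}{p-1}=\tau$. So (10) gives $\Delta\le w_i$. ∎

By (14) and Lemma 10,
$$N-1\ge m\big(y_1+\min(\Delta,\tau)\big).\tag{16}$$
If $\Delta\le\tau$, this reads $N-1\ge md$, which is (1). We finish by showing that $\Delta>\tau$ forces $N>2^{n-2}$.

Put $k=\lfloor n/3\rfloor\ge3$. We need two elementary estimates:
$$\binom{4k-1}{k}\ge2^{3k-2},\qquad (p+2)\binom{2p}{p-1}\ge4^p .\tag{17}$$
For $k=3$ and $p=3$ they read $165\ge128$ and $75\ge64$. When $k$ increases by one, the first left side is multiplied by
$$\frac{4(4k+1)(4k+2)(4k+3)}{(3k+1)(3k+2)(3k+3)},$$
which increases with $k$ and exceeds $8$ at $k=3$. When $p$ increases by one, the second left side is multiplied by
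$$\frac{(2p+2)(2p+1)(p+3)}{p(p+2)^2}>4.$$
This proves (17) by induction.

Assume $\Delta>\tau$. The three central binomial coefficients of order $2p$ are each at least $\tau$, so $3\tau\le4^p$. Also $2p\le n-4\le3k-2$. Hence
$$3\tau\le 2^{3k-2}\le\binom{4k-1}{k}\le\binom{n-1+k}{k}.$$
If $y_1<3\tau$, part 3 of Proposition 6 would give $\Delta\le ky_1/n<\tau$, a contradiction. So $y_1\ge3\tau$, and (16) gives $N-1\ge4m\tau$.

If $n=2p+4$, then $m\ge p+2$. If $n=2p+5$, then $m=2(p+2)$. In both cases (17) gives $4m\tau\ge2^{n-2}$. Thus $N>2^{n-2}$, which completes the proof of **Theorem C**. ∎

## References

[A] A. Al Helal, *Degree of ball maps with maximum geometric rank*, arXiv:2410.14959.

[DKR] J. P. D'Angelo, Š. Kos, E. Riehl, *A sharp bound for the degree of proper monomial mappings between balls*, J. Geom. Anal. 13 (2003), 581–593.

[DL] J. P. D'Angelo, J. Lebl, *On the complexity of proper holomorphic mappings between balls*, Complex Var. Elliptic Equ. 54 (2009), 187–204.

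[Fo] F. Forstnerič, *Extending proper holomorphic mappings of positive codimension*, Invent. Math. 95 (1989), 31–61.

[GN] Y. Gao, S.-C. Ng, *Local orthogonal maps and rigidity of holomorphic mappings between real hyperquadrics*, arXiv:2110.04046; *A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture*, arXiv:2110.07673.

[H1] X. Huang, *On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions*, J. Differential Geom. 51 (1999), 13–33.

[H2] X. Huang, *On a semi-rigidity property for holomorphic maps*, Asian J. Math. 7 (2003), 463–492.

[HJX] X. Huang, S. Ji, D. Xu, *A new gap phenomenon for proper holomorphic mappings from $B^n$ into $B^N$*, Math. Res. Lett. 13 (2006), 515–529.

[HJY] X. Huang, S. Ji, W. Yin, *On the third gap for proper holomorphic maps between balls*, Math. Ann. 358 (2014), 115–142; arXiv:1201.6440.

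[HSY] T. Hu, M. Shi, P. Yuan, *Sharp degree bound for rational proper maps from $\mathbb B^2$ to $\mathbb B^4$*, arXiv:2609.15698.

[JY] S. Ji, W. Yin, *D'Angelo conjecture in the third gap interval*, Math. Z. 295 (2020), 1583–1595.

[KZ] S.-Y. Kim, D. Zaitsev, *Rigidity of proper holomorphic maps between bounded symmetric domains*, Math. Ann. 362 (2015), 639–677.

[LP] J. Lebl, H. Peters, *Polynomials constant on a hyperplane and CR maps of spheres*, Illinois J. Math. 56 (2012), 155–175.

[LW] L. H. Loomis, H. Whitney, *An inequality related to the isoperimetric inequality*, Bull. Amer. Math. Soc. 55 (1949), 961–962.

[Ma] F. S. Macaulay, *Some properties of enumeration in the theory of modular systems*, Proc. London Math. Soc. 26 (1927), 531–555.

[Me] F. Meylan, *Degree of a holomorphic map between unit balls from $\mathbb C^2$ to $\mathbb C^n$*, Proc. Amer. Math. Soc. 134 (2006), 1023–1030.

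[OSS] C. Okonek, M. Schneider, H. Spindler, *Vector Bundles on Complex Projective Spaces*, Birkhäuser, 1980.

[WYZ] Z. Wang, C. Yue, X. Zhou, *A proof of Ebenfelt's weak SOS conjecture*, arXiv:2609.27665.
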